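\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ax}{\mathbf{a}}
\newcommand{\ol}{\overline}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Boundary $C^2$ regularity for optimal transport potentials:\\
the sharp modulus of continuity of the normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how smooth the boundaries must be for optimal transport potentials to be $C^2$ up to the boundary. Let the domains be mutually $c$-convex and of class $C^{1,\omega}$, and let the cost be $C^{2,\omega}$, bi-twisted and nondegenerate, and satisfy Loeper's form of the weak Ma--Trudinger--Wang condition. Under a mild monotonicity assumption on $\omega$, we prove that divergence of $\int_0(\log\omega(r)/\log r)^2\,dr/r$ implies global $C^2$ regularity for all positive Dini densities. H\"older data give $C^{2,\gamma}$ regularity with no loss of exponent. If the integral converges and $n\ge3$, we construct strongly convex $C^{1,\omega}$ domains between which the optimal map is not Lipschitz. The densities are constant, and the cost can be quadratic or satisfy A3s. In particular, $C^{1,\mathrm{Dini}}$ boundaries are not enough. The regularity proof rests on a monotonicity formula that uses no second derivatives of the potentials.
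\end{abstract}

\section{Introduction}

This paper studies the smoothness that the two boundaries must have for the potentials of an optimal transport problem to be twice differentiable up to the boundary. Hong and Wang \cite{HW} proved $C^{2,\min\{\alpha,\beta\}}$ regularity for smooth costs satisfying the strong Ma--Trudinger--Wang condition A3s, mutually $c$-convex $C^{1,\beta}$ domains, and $C^{0,\alpha}$ densities. Linear theory suggests that H\"older continuity of the normals can be weakened to Dini continuity. We show that this is false in dimensions $n\ge3$, and we find the correct condition.

A \emph{modulus} is a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(r)\,dr/r<\infty$. The class $C^{k,\omega}$ consists of the functions whose derivatives of order $k$ have modulus of continuity $C\omega$. Set
\[
I(\omega):=\int_0^{1/2}\Big(\frac{\log\omega(r)}{\log r}\Big)^2\frac{dr}{r}.
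\]
Let $\Omega,\Lambda\subset\R^n$ be bounded domains with densities $\rho,\bar\rho$ of equal mass. We write $u,v$ for the Kantorovich potentials and $T$ for the optimal map. The main results are the following.

\begin{theorem}\label{main}
Let $n\ge2$. Let $\omega$ be a modulus such that $\omega(r)|\log r|^3$ is nondecreasing near $0$ and
\[
I(\omega)=\infty.
\]
Suppose that $\Omega,\Lambda$ are mutually $c$-convex $C^{1,\omega}$ domains. Let $c$ be $C^{2,\omega}$ near $\ol\Omega\times\ol\Lambda$ and satisfy \textup{A1}, \textup{A2} and Loeper's condition \textup{L} on $\ol\Omega\times\ol\Lambda$. Let $\rho,\bar\rho$ be positive on the closures, with a Dini modulus $\omega_\rho$.
\begin{enumerate}
\item[(i)] We have $u\in C^2(\ol\Omega)$ and $v\in C^2(\ol\Lambda)$, and $T:\ol\Omega\to\ol\Lambda$ is a $C^1$ diffeomorphism.
\item[(ii)] If $\omega(r)=r^\beta$ and $\omega_\rho(r)=Cr^\alpha$ with $0<\alpha,\beta<1$, then $u\in C^{2,\gamma}(\ol\Omega)$ and $v\in C^{2,\gamma}(\ol\Lambda)$, where $\gamma=\min\{\alpha,\beta\}$.
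\end{enumerate}
Once the additive constant is fixed, these norms are bounded in terms of the domains, the cost, $\omega_\rho$, and positive upper and lower bounds for the densities.
\end{theorem}

\begin{theorem}\label{counter}
Let $n\ge3$ and let $\omega$ be any modulus with $I(\omega)<\infty$. There are bounded, strongly convex $C^{1,\omega}$ domains $\Omega,\Lambda$ of equal volume, and $\varsigma_0>0$, with the following property. For every cost
\[
c(x,y)=-x\cdot y-\varsigma|x|^2|y|^2,\qquad 0\le\varsigma\le\varsigma_0,
\]
the domains are mutually $c$-convex, conditions \textup{A1}, \textup{A2} and \textup{L} hold, and \textup{A3s} holds if $\varsigma>0$. Nevertheless, for $\rho=\bar\rho=1$ the map $T$ is not Lipschitz and $u\notin C^{1,1}(\ol\Omega)$. Moreover, the normals at some $x\in\partial\Omega$ and at $T(x)\in\partial\Lambda$ are orthogonal.
\end{theorem}

For example, let $n\ge3$ and $\omega(r)=\exp(-|\log r|^\vartheta)$ near $0$, with $0<\vartheta\le 1$. Then $C^2$ regularity holds for all admissible data if and only if $\vartheta\ge1/2$. It fails for every modulus $|\log r|^{-M}$. Thus the Dini condition suffices for the densities but not for the normals. Both Theorem~\ref{main}(i) and Theorem~\ref{counter} appear to be new even for the quadratic cost. Since A3s implies A3w, which implies L, Theorem~\ref{main}(ii) contains the theorem of \cite{HW}. It needs only a $C^{2,\beta}$ cost, for which the MTW tensor need not exist.

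The proof of Theorem~\ref{main} starts from the fact that the supporting functions are almost convex at small scales. We dilate the source and the target separately and add the two resulting inequalities. This gives a monotonicity formula, which shows that the shape of the sections changes at a rate that is square integrable in the logarithm of the height. By Hardy's inequality, the condition $I(\omega)=\infty$ then provides scales at which the boundaries are still flat after the sections have been normalized. At these scales the blow-up is quadratic, and harmonic approximation finishes the proof. For Theorem~\ref{counter} we perturb a Lorentz cone so that the sections degenerate at a prescribed square integrable rate. We then round off its vertex in a way that the degenerating sections do not detect.

Two questions remain open. We do not know whether Dini normals suffice when $n=2$, and we do not claim that the modulus required of $D^2c$ in (i) is optimal.

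\section{The optimal transport problem}

The Kantorovich problem minimizes $\int c\,d\pi$ over measures $\pi$ on $\ol\Omega\times\ol\Lambda$ with marginals $\rho\,dx$ and $\bar\rho\,dy$; see \cite{Vi}.

For the cost $-x\cdot y$, global regularity on smooth uniformly convex domains is due to Delano\"e \cite{De}, Caffarelli \cite{Ca} and Urbas \cite{Ur}. Chen, Liu and Wang \cite{CLW} treated convex $C^{1,1}$ domains. Collins and Tong \cite{CT} discovered a monotonicity formula and reached convex $C^{1,\beta}$ domains, where they also noted that Dini densities give $C^2$ potentials. According to \cite{CFT}, this is the weakest boundary hypothesis previously known to give higher regularity.

For general costs, Ma, Trudinger and Wang \cite{MTW} introduced condition A3s, and Trudinger and Wang \cite{TW} proved global smoothness under A3w on smooth uniformly $c$-convex domains. Loeper \cite{Lo} showed that A3w is necessary for continuity of optimal maps and found its synthetic form. Interior theories were developed in \cite{LTW,FKM,GK}. As reported in \cite{JLLS}, Li, Wang and Wang recently obtained global Sobolev and H\"older estimates under A3w on uniformly $c$-convex domains. Hong and Wang \cite{HW} extended the formula of \cite{CT} to A3s costs by means of the Kim--McCann metric \cite{KM}.

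Several ideas below come from this literature. The route from monotonicity through blow-up to obliqueness is that of \cite{CT,HW}, although our monotone quantity is different. Collins, Firester and Tong \cite{CFT} use a Mahler-type functional built from the sections of both potentials, and they relate the failure of $C^{1,1}$ regularity to affine degenerations of cones. Theorem~\ref{counter} is in that spirit. Quantitative quasiconvexity and the volume bound for sections go back to \cite{FKM,GK}; see also \cite{Je}. Section~\ref{sec:reg} is a variant of the $\epsilon$-regularity theories in \cite{DF,CF,GO,MO}, and the last two introduced harmonic approximation in this setting.

\section{The Ma--Trudinger--Wang conditions}\label{sec:mtw}

Put $b=-c$. The letters $C$ and $c_0$ denote large and small positive constants that may change from line to line, and $A\approx B$ means $c_0B\le A\le CB$. In Sections~\ref{sec:mtw}--\ref{sec:cont} the modulus $\omega$ is arbitrary. Every statement there has a dual one, with source and target exchanged.

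\begin{definition}
Condition \textup{A1} says that $D_yb(\cdot,y)$ is injective on $\ol\Omega$ and $D_xb(x,\cdot)$ is injective on $\ol\Lambda$, for all $(x,y)\in\ol\Omega\times\ol\Lambda$. Condition \textup{A2} says that $\det D^2_{xy}b\ne0$ there. The domains are \emph{mutually $c$-convex} if all the sets $D_yb(\Omega,y)$ and $D_xb(x,\Lambda)$ are convex.
\end{definition}

Given a \emph{focus} $y_0\in\ol\Lambda$, we use the coordinates $q=D_yb(x,y_0)$, in which $\Omega$ becomes a convex set $Q$. Segments in these coordinates are the \emph{$c$-segments}. The \emph{mountain} of $y\in\ol\Lambda$ is the function
\[
f_y(q)=b(x,y)-b(x,y_0).
\]

\begin{definition}
Condition \textup{L} says that, for every focus, all mountains have convex sublevel sets in $\ol Q$, and that the dual statement holds.
\end{definition}

For a $C^4$ cost, A3w requires $(b_{ij\bar k\bar l}-b_{ij\bar a}b^{\bar am}b_{m\bar k\bar l})\xi^i\xi^j\eta^{\bar k}\eta^{\bar l}\ge0$ whenever $b_{i\bar k}\xi^i\eta^{\bar k}=0$. Condition A3s requires strict inequality for such $\xi,\eta\ne0$. Under A1, A2 and mutual $c$-convexity, A3w implies L \cite{Lo,KM}.

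By A1, A2 and compactness, the maps $x\mapsto q$ are uniformly bi-Lipschitz. Hence each $Q$ contains a ball of a fixed radius $\varrho$. Integrating $D^2_{xy}b$ along a $c$-segment from $y_0$ to $y$, we also get
\begin{equation}\label{grad}
|Df_y(q)|\approx|y-y_0|,\qquad |Df_y(q)-Df_y(q')|\le C\omega(|q-q'|)\,|y-y_0|.
\end{equation}

\begin{lemma}\label{convex}
Let $f$ be a mountain, $q_0,q_1\in\ol Q$, $q_s=(1-s)q_0+sq_1$ and $f_s=f(q_s)$. The following hold with constants independent of $f$ and of the focus.
\begin{enumerate}
\item[(a)] If $r=|q_1-q_0|$ is small, then $f_s\le(1-s)f_0+sf_1+C\omega(r)|f_1-f_0|$ for $0\le s\le1$.
\item[(b)] For each $s\in(0,1)$ there is $c_s\in(0,1)$ such that $f_1\le f_0$ implies $f_s\le(1-c_s)f_0+c_sf_1$.
\item[(c)] There is $s_0\in(0,1)$ such that $f_{s_0}\le f_0+\frac12(f_1-f_0)_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $f\not\equiv0$ and $\Delta:=f_1-f_0\ge0$. Put $\xi=Df(q_0)$. Since $Q$ contains a ball of radius $\varrho$, there is $z\in\ol Q$ such that $a:=\xi\cdot(z-q_0)$ satisfies $|a|\ge\varrho|\xi|$. By \eqref{grad}, $\Delta\le C|a|r$, and
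\[
Df(q)\cdot(z-q')=a\,(1+O(\omega(r)))\qquad\text{for }q,q'\in\ol Q\cap B_{Cr}(q_0).
\]
If $a<0$, there is $\tau=(1+O(\omega(r)))\Delta/|a|$ with $f(q_1+\tau(z-q_1))=f_0$. Condition L gives $f(q_s+s\tau(z-q_1))\le f_0$. Therefore $f_s\le f_0+s\Delta(1+C\omega(r))$. If $a>0$, we move $q_0$ towards $z$ until $f$ reaches $f_1$. The same argument gives $f_s\le f_1-(1-s)\Delta(1-C\omega(r))$.

(b), (c) Divide $[q_0,q_1]$ into $2N$ equal parts, and let $d_1,\dots,d_{2N}$ be the increments of $f$. Fix $N$ so large that (a) applies to any two adjacent parts with $C\omega(r)\le1/6$. If $d_k>0$, then $d_{k+1}\ge0$ by L, and then $d_{k+1}\ge d_k/2$ by (a). If $f_{1/2}>f_0$, some $k\le N$ has $d_k\ge(f_{1/2}-f_0)/N$, so $f_1-f_{1/2}\ge2^{-N}(f_{1/2}-f_0)/N$. Thus there is $\kappa<1$ with
\[
f_{1/2}\le\kappa\max\{f_0,f_1\}+(1-\kappa)\min\{f_0,f_1\}.
\]
Iteration gives $f_{2^{-k}}\le f_0+\kappa^k(f_1-f_0)_+$, which proves (c). If $f_1\le f_0$, it gives $f_{2^{-k}}\le f_0-(1-\kappa)^k(f_0-f_1)$. By L this bound also holds for $f_s$ when $s\ge2^{-k}$, which proves (b).
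\end{proof}

\section{Optimal transport potentials and normalization}

\subsection{Potentials and sections}

Kantorovich duality \cite[Theorem 5.10]{Vi} gives Lipschitz functions with
\[
u(x)=\max_{y\in\ol\Lambda}\,[b(x,y)-v(y)],\qquad v(y)=\max_{x\in\ol\Omega}\,[b(x,y)-u(x)].
\]
The optimal plan $\pi$ is concentrated on the zero set $\Sigma$ of $g(x,y):=u(x)+v(y)-b(x,y)\ge0$. We call $x,y$ \emph{partners} if $(x,y)\in\Sigma$. The potentials are locally semiconvex. At an interior point of differentiability, $Du(x)=D_xb(x,y)$ determines the partner, so $(u,v)$ is unique up to the change $(u+a,v-a)$. If all partners of points of a set $X$ lie in a set $Y$, the marginal conditions give $|X|\le C|Y|$.

Define the sections
\[
S_t(y_0)=\{x\in\ol\Omega: g(x,y_0)\le t\},\qquad S^*_t(x_0)=\{y\in\ol\Lambda: g(x_0,y)\le t\}.
\]
We view them in the coordinates with focus $y_0$ and $x_0$, respectively.

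\begin{lemma}\label{core}
Let $(x_0,y_0)\in\Sigma$, $t>0$ and $S_t=S_t(y_0)$.
\begin{enumerate}
\item[(a)] The set $S_t$ is convex, and its dilation by $s_0$ about $x_0$ lies in $S_{t/2}$.
\item[(b)] Let $z+\cE\subset S_t\subset z+n\cE$ be the John ellipsoid, and let $y$ be a partner of a point of $z+\frac12\cE$. Then $\operatorname{osc}_{S_t}f_y\le C_1t$, and $y\in S^*_{C_1t}(x_1)$ for every partner $x_1$ of $y_0$.
\item[(c)] $|S_t(y_0)|\approx|S_t^*(x_0)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $g(\cdot,y_0)$ vanishes at $x_0$ and is a supremum of mountains plus constants. Hence (a) follows from L and Lemma~\ref{convex}(c).

For (b), let $y$ be a partner of $q\in z+\frac12\cE$ and put $f=f_y$. Since $g(q,y)=0$, for all $q'$ we have
\begin{equation}\label{gap}
0\le g(q',y)=g(q',y_0)-g(q,y_0)+f(q)-f(q').
\end{equation}
Thus $f\le f(q)+t$ on $S_t$. Suppose that $q'\in S_t$ and $f(q')<f(q)$. The point $q''=q+(q-q')/(4n)$ lies in $S_t$, and $f(q'')\ge f(q)$ by L. Lemma~\ref{convex}(b), with $s=1/(4n+1)$, gives
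\[
c_s\,(f(q'')-f(q'))\le f(q'')-f(q)\le t.
\]
This bounds the oscillation of $f$. Now \eqref{gap} at the point $x_1$ gives $g(x_1,y)\le C_1t$.

Finally, (b) and the dual of (a) give $|S_t|\le C|S^*_{C_1t}(x_0)|\le C|S^*_t(x_0)|$. The reverse inequality is dual.
\end{proof}

\subsection{Normalization at a transport pair}

To \emph{normalize at} $(x_0,y_0)\in\Sigma$, we replace $u,v,b$ by
\[
g(x,y_0),\qquad g(x_0,y),\qquad b(x,y)-b(x,y_0)-b(x_0,y)+b(x_0,y_0).
\]
This leaves $g$ unchanged. With $M=D^2_{xy}b(x_0,y_0)$, we then use the coordinates $q=D_yb(x,y_0)$ and $p=M^{-1}D_xb(x_0,y)$, in which the domains are convex sets $Q,P$. Now $S_t=\{u\le t\}$ and $S_t^*=\{v\le t\}$. The functions $b(\cdot,p)$ and $b(q,\cdot)$ are mountains vanishing at $0$, and
\begin{equation}\label{coords}
\begin{gathered}
|D^2_{qp}b-I|\le C\omega(|q|+|p|),\\
|q-M^T(x-x_0)|\le C|q|\,\omega(|q|),\qquad |p-(y-y_0)|\le C|p|\,\omega(|p|).
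\end{gathered}
\end{equation}

A \emph{frame} is obtained by making affine changes of $x$ and of $y$, subtracting a $C^{2,\omega}$ function of $x$ from $b$ and $u$, subtracting one of $y$ from $b$ and $v$, and dividing $b,u,v$ by a positive number. The densities are transformed as measures and may be multiplied by a common constant. A frame describes the same transport problem.

\section{Boundary continuity}\label{sec:cont}

\begin{proposition}\label{homeo}
The set $\Sigma$ is the graph of a homeomorphism $T:\ol\Omega\to\ol\Lambda$. Moreover, $T(\Omega)=\Lambda$, $u\in C^1(\ol\Omega)$ and $Du=D_xb(x,T(x))$.
\end{proposition}

\begin{proof}
Suppose that the set $X$ of partners of $y_0$ has more than one point. The initial velocities $\dot y$ of the $c$-segments $y_s$ from $y_0$ into $\Lambda$ fill an open set. Choose one for which $\dot y\cdot q$ is not constant on $X$. Let $x_0\in X$ maximize this function, and let $x_1\in X$ give a smaller value. As $s\downarrow0$,
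\[
g(x_0,y_s)=\max_x\big[s\,\dot y\cdot(q(x)-q(x_0))-g(x,y_0)\big]+o(s)=o(s),
\]
because the maximum points accumulate in $X$. Choose $t=t(s)>0$ with $t=o(s)$ and $y_s\in K:=S^*_{C_1t}(x_0)$.

The function $f^*=g(x_0,\cdot)-g(x_1,\cdot)$ is a dual mountain with focus $x_0$, plus a constant. It satisfies $f^*\le C_1t$ on $K$ and $f^*(y_s)\le-c_0s$. Fix $\theta\in(0,1)$, and let $K'\subset K$ be the dilation of $K$ by $1-\theta$ about $y_s$. By L and Lemma~\ref{convex}(b), for small $s$,
\[
f^*\le C_1t+c_\theta f^*(y_s)<-C_1t\qquad\text{on }K'.
\]
Hence $K'$ does not meet $S^*_{C_1t}(x_1)$. Lemma~\ref{core} gives
\[
|S_t(y_0)|\le C|K\cap S^*_{C_1t}(x_1)|\le Cn\theta|K|\le C\theta|S_t(y_0)|,
\]
with $C$ independent of $\theta$. This is impossible for small $\theta$.

So every point of $\ol\Lambda$, and dually of $\ol\Omega$, has exactly one partner. As $\Sigma$ is compact, $T$ is a homeomorphism. Invariance of domain gives $T(\Omega)=\Lambda$. The formula for $Du$ follows from the supporting inequalities at two nearby points and the continuity of $T$.
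\end{proof}

Until the end of Section~\ref{sec:blow}, fix a pair $(x_0,y_0)\in\Sigma$ and normalize at it. Constants may depend on this pair. By Proposition~\ref{homeo},
\[
d_t:=\max\{\operatorname{diam}S_t,\operatorname{diam}S^*_t\}\to0\qquad\text{as }t\to0.
\]

\begin{lemma}\label{vol}
For small $t$ we have $|S_t|\le Ct^{n/2}$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n$ be the principal semiaxes of $\cE$ in Lemma~\ref{core}, and set $\Phi_i(p)=(b(z+a_i,p)-b(z,p))/|a_i|$. By \eqref{coords}, $D\Phi$ is close to a constant orthogonal matrix on the small convex set $S^*_{C_1t}$. So $\Phi$ is injective there, with Jacobian at least $1/2$ in absolute value. By Lemma~\ref{core}(b), $T(z+\frac12\cE)$ lies in $S^*_{C_1t}\cap\{|\Phi_i|\le C_1t/|a_i|\text{ for all }i\}$. Hence $|\cE|\le Ct^n/|\cE|$.
\end{proof}

\section{The monotonicity formula}

From now until the end of Section~\ref{sec:reg}, the hypotheses of Theorem~\ref{main} are in force. In this section the densities are written in the coordinates $q,p$. For small $t$, define on $\Sigma$
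\[
U=\min\{u/t,1\},\qquad V=\min\{v/t,1\}.
\]
We regard $U,V$ as functions of either $q$ or $p$. For $\varphi=1$ or $\varphi=(\xi\cdot q)^2$, put $Z_\varphi(t)=\int_Q\varphi\,(1-U)^2\,dq$. Let $Z_1^*(t)=\int_P(1-V)^2\,dp$, and set
\begin{gather*}
Z=\rho(0)Z_1+\bar\rho(0)Z_1^*,\qquad \chi(t)=t^{-n/2}Z(t),\qquad \eta(t)=\frac1{Z(t)}\int(U-V)^2\,d\pi,\\
W_\xi(t)=\max_{S_t}|\xi\cdot q|,\qquad \sigma(t)=\sqrt{\omega(d_t)}+\omega_\rho(d_t).
\end{gather*}
Lemma~\ref{core}(a) gives $Z_\varphi\approx\int_{S_t}\varphi$. Also $|\xi\cdot q|\ge W_\xi/2$ on the dilation of $S_t$ by $1/4$ about a maximum point. With Lemmas~\ref{core}(c) and~\ref{vol}, this yields
\begin{equation}\label{sizes}
Z\approx|S_t|\approx|S_t^*|,\qquad Z_{(\xi\cdot q)^2}\approx W_\xi^2Z,\qquad \chi\le C.
\end{equation}

\begin{theorem}[Monotonicity formula]\label{mono}
For small $t$ and $\xi\ne0$,
\[
t\frac{d}{dt}\log\chi\le-\eta+C\sigma,\qquad
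t\frac{d}{dt}\log\big(t^{-1-n/2}Z_{(\xi\cdot q)^2}\big)\le C\sqrt\eta+C\sigma.
\]
\end{theorem}

\begin{proof}
\step{Step 1: Dilation of the source.}
Put $\kappa=\sqrt{\omega(d_t)}$ and $\mu=1+\kappa$. Let $q\neq 0$ satisfy $\mu q\in S_t$, and let $p$ be its partner. The mountain $f=b(\cdot,p)$ has $f(0)=0$ and $f(q)=u(q)+v(p)>0$, so $f(\mu q)>0$ by L. Lemma~\ref{convex}(a) on $[0,\mu q]$ gives $f(\mu q)\ge(\mu-C\kappa^2)f(q)$. Therefore
\[
u(\mu q)\ge f(\mu q)-v(p)\ge u(q)+(\kappa-C\kappa^2)(u(q)+v(p)).
\]
It follows that $(1-U(\mu q))^2\le(1-U-\kappa(U+V))^2+C\kappa^2$, where the right side is evaluated at $q$. Let $k\in\{0,2\}$ be the degree of $\varphi$. Changing variables and using $\mu^{-1}S_t\subset S_t$, we obtain
\[
Z_\varphi\le\mu^{n+k}\Big[Z_\varphi-2\kappa\int_Q\varphi\,(1-U)(U+V)\,dq+C\kappa^2Z_\varphi\Big].
\]
Divide by $2\kappa\mu^{n+k}$ and use $tZ_\varphi'=2\int_Q\varphi\,(1-U)U\,dq$. The result is
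\begin{equation}\label{virial}
tZ_\varphi'+\int_Q\varphi\,(1-U)(V-U)\,dq\le\Big(\frac{n+k}2+C\kappa\Big)Z_\varphi.
\end{equation}

\step{Step 2: Addition of the dual inequality.}
Multiply \eqref{virial} for $\varphi=1$ by $\rho(0)$, multiply its dual by $\bar\rho(0)$, and add. The two integrands are bounded and supported in $S_t$ and $S_t^*$. So replacing $\rho(0)\,dq$ and $\bar\rho(0)\,dp$ by $d\pi$ costs at most $C\sigma Z$. The first inequality of the theorem now follows from
\[
(1-U)(V-U)+(1-V)(U-V)=(U-V)^2.
\]
For $\varphi=(\xi\cdot q)^2$, the Cauchy--Schwarz inequality and \eqref{sizes} bound the absolute value of the integral in \eqref{virial} by $CW_\xi^2Z\sqrt\eta\le C\sqrt\eta\,Z_\varphi$. This proves the second inequality.
\end{proof}

Fix a small $t_0$ and put $G(t)=\int_t^{t_0}\sqrt{\eta(s)}\,ds/s$. John's theorem, applied to the convex hull of $S_t\cup(-S_t)$, gives a positive definite matrix $A_t$ with
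\[
S_t\subset A_t\ol B_1,\qquad |A_t\xi|\approx W_\xi(t),\qquad \det A_t\approx|S_t|.
\]

\begin{proposition}\label{shape}
We have $\int_0^{t_0}\eta\,dt/t<\infty$ and $|S_t|\approx t^{n/2}$. For $h\ge1$ and $ht\le t_0$,
\begin{gather}
W_\xi(ht)\le Ch^{2/3}W_\xi(t),\label{growth}\\
t^{-1/2}\|A_t\|+t^{1/2}\|A_t^{-1}\|\le \mathcal K(t):=Ce^{CG(t)}=t^{-o(1)}.\label{ecc}
\end{gather}
The dual of \eqref{growth} also holds.
\end{proposition}

\begin{proof}
Integrate Theorem~\ref{mono} from $t$ to $t'\in(t,t_0]$ and use \eqref{sizes}. We get
\begin{gather}
\int_t^{t'}\eta\,\frac{ds}s\le\log\frac{\chi(t)}{\chi(t')}+C\int_t^{t'}\sigma\,\frac{ds}s,\label{int1}\\
\frac{W_\xi(t')^2}{t'}\le C\,\frac{W_\xi(t)^2}{t}\,\frac{\chi(t)}{\chi(t')}\exp\Big(C\int_t^{t'}(\sqrt\eta+\sigma)\frac{ds}s\Big).\label{int2}
\end{gather}
First take $t'=t_0$. Since $\chi\le C$ and $\sigma\to0$, \eqref{int1} and Cauchy--Schwarz give $G(t)=o(|\log t|)$. Then \eqref{int2} gives $\|A_t^{-1}\|\le t^{-1/2-o(1)}$. As $\det A_t\le Ct^{n/2}$, it follows that $\|A_t\|\le t^{1/2-o(1)}$. The same holds for the dual sections, so $d_t\le t^{1/3}$ for small $t$.

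Now $\sqrt{\omega(r)}\le C|\log r|^{-3/2}$ and $\omega_\rho$ is Dini, so $\int_0^{t_0}\sigma\,ds/s<\infty$. By \eqref{int1}, $\chi\ge c_0$ and $\int_0^{t_0}\eta\,ds/s<\infty$. In particular $G(t)-G(ht)\le C\sqrt{\log h}$. Thus \eqref{int2} gives \eqref{growth} and the bound for $A_t^{-1}$. The determinant gives the bound for $A_t$.
\end{proof}

\section{Blow-up analysis}\label{sec:blow}

We use the J\"orgens--Calabi--Pogorelov theorem in the following form: a convex Alexandrov solution of $\det D^2u=\text{const}>0$ on $\R^n$ is a quadratic polynomial; see \cite{CL}.

\begin{proposition}\label{blow}
Let $\cC=\R^n$ if $x_0\in\Omega$, and $\cC=\R^n_+=\{x_n>0\}$ if $x_0\in\partial\Omega$. There is a sequence of frames centered at $(x_0,y_0)$ in which the following hold on every bounded set.
\begin{enumerate}
\item[(a)] $b\to x\cdot y$ in $C^2$ and $\rho,\bar\rho\to1$ uniformly. Both domains converge to $\cC$, with $C^1$ convergence of the boundaries.
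\item[(b)] $D^2b$, the densities and the normals have a modulus $\varpi_j\le C_j(\omega+\omega_\rho)$ with $\int_0^1\varpi_j\,dr/r\to0$.
\item[(c)] $u,v\to\frac12|\cdot|^2$ and $T,T^{-1}\to\mathrm{id}$ uniformly.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1: Choice of heights.}
Write $t=e^{-\tau}$ and $\psi(\tau)=-\log\omega(e^{-\tau})$. Proposition~\ref{shape} and Hardy's inequality give $\int^\infty(G(e^{-\tau})/\tau)^2d\tau<\infty$. The hypothesis $I(\omega)=\infty$ says that $\int^\infty(\psi(\tau/3)/\tau)^2d\tau=\infty$. Hence there are $\tau_j\to\infty$ with
\[
G(e^{-\tau_j})+\log\tau_j=o(\psi(\tau_j/3)).
\]
Monotonicity of $\omega(r)|\log r|^3$ gives $\int_0^r\omega\,ds/s\le\omega(r)|\log r|$ for small $r$. So along $t=t_j=e^{-\tau_j}$,
\begin{equation}\label{good}
\mathcal K(t)^2\Big(\omega(t^{1/3})+\int_0^{t^{1/3}}\omega\,\frac{ds}s\Big)\to0.
\end{equation}

\step{Step 2: The rescaled data.}
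Put $x=x_0+M^{-T}A_t\hat x$ and $y=y_0+tA_t^{-1}\hat y$. Divide the normalized $b,u,v$ by $t$ and the transformed densities by $t^{n/2}$, and mark the results with hats. By \eqref{ecc}, $D^2\hat b$, the normals and the densities have on bounded sets the modulus
\[
\varpi_j(r)=C\mathcal K(t)^2\omega(t^{1/3}r)+C\omega_\rho(t^{1/3}r).
\]
By \eqref{good}, this proves (b). It also gives $\hat b\to\hat x\cdot\hat y$ in $C^2$, since the difference vanishes to second order at the origin. Along a subsequence the densities tend to constants $a,a^*>0$, and the domains tend to $\cH,\cH^*$. These are both $\R^n$ if $x_0\in\Omega$, and both half-spaces through $0$ otherwise.

By \eqref{coords} and \eqref{good}, the coordinates $\hat q=A_t^{-1}q$ and $\hat p=t^{-1}A_tp$ differ from $\hat x,\hat y$ by $o(1)$ on bounded sets. We may therefore work in $\hat q,\hat p$. There the domains $\hat Q,\hat P$ are convex, and $|\hat b|\le2|\hat q||\hat p|$ on bounded sets for large $j$.

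\step{Step 3: Compactness.}
We have $\hat S_1\subset \ol B_1$, and $\hat S_h\subset B_{Ch^{2/3}}$ for each $h\ge1$ by \eqref{growth}. We claim that
\begin{equation}\label{trap}
\hat S_h\subset \ol B_{h/(3R)}\quad\Longrightarrow\quad\hat T^{-1}(\hat P\cap B_R)\subset\hat S_h.
\end{equation}
Otherwise, by connectedness, there are partners with $|\hat p|<R$ and $\hat u(\hat q)=h$. Then $h\le\hat b(\hat q,\hat p)\le2h/3$, which is absurd. So $\hat T^{-1}$ is locally bounded, uniformly in $j$.

Taking $h=1$ and $R=1/3$ in \eqref{trap} gives $\hat v\le\hat b\le1$ on $\hat P\cap B_{1/3}$. Thus the convex set $\hat S_1^*$ contains $0$ and a ball of fixed radius in $B_{1/3}$. Its volume is bounded, so it is bounded. The dual of \eqref{growth} gives $\hat S_h^*\subset B_{Ch^{2/3}}$, and the dual of \eqref{trap} shows that $\hat T$ is locally bounded too.

Hence $\hat u,\hat v$ are locally uniformly Lipschitz. Along a subsequence they converge to functions $u_\infty,v_\infty\ge0$ on $\ol\cH,\ol{\cH^*}$, which vanish at $0$ and tend to infinity at infinity. The limits satisfy $u_\infty(q)+v_\infty(p)\ge q\cdot p$, and every point has a partner giving equality. The plans converge locally to a measure on the equality set, with marginals $a\,dq|_{\cH}$ and $a^*dp|_{\cH^*}$.

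\step{Step 4: Obliqueness and the limit.}
In the boundary case, let $\nu,\nu^*$ be the inner normals of $\cH,\cH^*$. If $\nu\cdot\nu^*\le0$, then $-s\nu\in\ol{\cH^*}$ for all $s>0$. With $q$ a partner of $-s\nu$, we get $v_\infty(-s\nu)=-s\nu\cdot q-u_\infty(q)\le0$. This contradicts the growth of $v_\infty$. So $\nu\cdot\nu^*>0$, and a linear change preserving $q\cdot p$ makes $\cH=\cH^*=\R^n_+$. Extend $u_\infty$, $v_\infty$ and the plan by reflection. Since $|q_n||p_n|\ge q_np_n$, the properties in Step 3 now hold on $\R^n$.

In both cases $u_\infty,v_\infty$ are Legendre transforms of each other on $\R^n$. Almost every point has a single partner, so $a|X|=a^*|\partial u_\infty(X)|$ for Borel sets $X$. Hence $u_\infty=\frac12q\cdot Nq$ with $N>0$. In the boundary case $N$ commutes with the reflection. The change $(N^{1/2}q,N^{-1/2}p)$ preserves $\cC$ and makes both potentials $\frac12|\cdot|^2$. The limiting map is then the identity, so the two limiting densities are equal, and we divide by their value. This proves (a) and (c).
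\end{proof}

\section{$C^2$ regularity of the potentials}\label{sec:reg}

\subsection{Harmonic approximation}

Let $\cC$ be an open convex cone, possibly $\R^n$, containing a ball $B_{c_0}(\ax)$ with $|\ax|=1$. Constants in this subsection depend only on $n$ and $c_0$. In a given frame, put $w=u-\frac12|x|^2$ and $w^*=v-\frac12|y|^2$.

\begin{definition}\label{close}
Let $0<\delta\le\epsilon$. A frame is \emph{$(\epsilon,\delta)$-close to $\cC$} if:
\begin{enumerate}
\item[(a)] $(\cC+\delta\ax)\cap B_1\subset\Omega\cap B_1\subset\cC-\delta\ax$, and likewise for $\Lambda$;
\item[(b)] $\|b-x\cdot y\|_{C^2(B_1\times B_1)}\le\delta$, and $|\rho-1|,|\bar\rho-1|\le\delta$ in $B_1$;
\item[(c)] $|w|\le\epsilon$ on $\ol\Omega\cap B_1$ and $|w^*|\le\epsilon$ on $\ol\Lambda\cap B_1$;
\item[(d)] $T$ and $T^{-1}$ send points of $B_{3/4}$ into $B_1$.
\end{enumerate}
\end{definition}

For partners in $B_1$ we have $w(x)+w^*(y)=-\frac12|x-y|^2+O(\delta)$. Hence
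\begin{equation}\label{disp}
|T(x)-x|+|Dw(x)|\le C\sqrt\epsilon\qquad\text{in }\ol\Omega\cap B_{3/4},
\end{equation}
and dually. The next lemma uses only Proposition~\ref{homeo} and continuity of the densities.

\begin{lemma}\label{harm}
Suppose that a frame is $(\epsilon,\delta)$-close to $\cC$ with $\epsilon$ small, and put $\delta'=\epsilon^{3/2}+\delta$. There is a harmonic function $\phi$ in $\cC\cap B_{1/4}$, with zero Neumann data on $\partial\cC$ in the weak sense, such that $|\phi|\le C\epsilon$ and
\[
|w(x)-\phi(x+\delta\ax)|\le C\delta',\qquad |w^*(y)+\phi(y+\delta\ax)|\le C\delta'
\]
for $x\in\ol\Omega\cap B_{1/5}$ and $y\in\ol\Lambda\cap B_{1/5}$. Moreover, $\int_{\Omega\cap B_{1/4}}|Dw|^2\le C\epsilon^2$.
\end{lemma}

\begin{proof}
\step{Step 1: Both differences are almost subharmonic.}
By Alexandrov's theorem, $Du$ and hence $T$ are differentiable almost everywhere. At such a point $D^2u-D^2_{xx}b=D^2_{xy}b\,DT$ is nonnegative. Comparing the masses of small balls and their images gives $\rho\le\bar\rho(T)|\det DT|$. By the arithmetic--geometric mean inequality, $\Delta w\ge-C\delta$ almost everywhere in $\Omega\cap B_{3/4}$. By semiconvexity this holds in distributions.

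Let $\nu$ be an inner unit normal to $\cC$ at $x\in\partial\cC\cap B_{2/3}$, and put $z=x+2\delta\ax$. Convexity of $\cC$ and (a) give $\nu\cdot T(z)\ge-\delta$, so $\nu\cdot Dw(z)\ge-C\delta$. Also $\nu\cdot\ax\ge c_0$ and $\nu\cdot x=0$. Therefore
\[
F(x)=w(x+2\delta\ax)+C\delta(|x|^2+\ax\cdot x)
\]
is a weak Neumann subsolution: $\int_\cC DF\cdot D\zeta\le0$ for all $0\le\zeta\in C_c^\infty(B_{2/3})$. The same is true of the function $F^*$ built from $w^*$.

Caccioppoli's inequality gives $\int_{\cC\cap B_{1/2}}|DF|^2\le C\epsilon^2$. The part of $\Omega\cap B_{1/4}$ outside $\cC+2\delta\ax$ has measure at most $C\delta$. With \eqref{disp}, this proves the gradient estimate.

\step{Step 2: Their sum is small.}
The inequality $u(z)+v(z)\ge b(z,z)$ gives $F+F^*\ge-C\delta$. Take $0\le\zeta\in C_c^\infty(B_{2/3})$ equal to $1$ on $B_{3/5}$. We use the transport relation, the bound $w^*\circ T\le-w+\delta$, and \eqref{disp}:
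\[
\int_\Lambda\zeta w^*\le-\int_\Omega(\zeta\circ T)\,w+C\delta\le-\int_\Omega\zeta w+C\delta'.
\]
Hence $\|F+F^*\|_{L^1(\cC\cap B_{1/2})}\le C\delta'$. The local maximum principle \cite[Theorem 4.1]{HL} applies after a bi-Lipschitz flattening of $\partial\cC$ and a reflection. It gives $|F+F^*|\le C\delta'$ in $\cC\cap \ol B_{1/4}$.

\step{Step 3: Comparison.}
Let $\phi$ solve the mixed problem with $\phi=F$ on $\cC\cap\partial B_{1/4}$. The weak maximum principle gives $F\le\phi$ and $\phi+F^*\le C\delta'$. So $|F-\phi|+|F^*+\phi|\le C\delta'$. It remains to note that $w(x)=F(x+\delta\ax)+O(\delta)$ by the Lipschitz bound for $u$, and likewise for $w^*$.
\end{proof}

\subsection{Iteration}

\begin{proposition}\label{eps}
For $\gamma'\in(0,1)$ there is $\bar\epsilon(n,\gamma')>0$ with the following property. Let a frame be $(\epsilon,\epsilon)$-close to $\cC=\R^n$ or $\R^n_+$, with $\epsilon\le\bar\epsilon$. In the second case, let the boundaries in $B_1$ be graphs over $\partial\cC$ with slopes at most $\epsilon$. Suppose that $D^2b$, the densities and the normals have a modulus $\varpi$ in $B_1$, with $\varpi(1)\le\epsilon$ and $\int_0^1\varpi\,dr/r\le\bar\epsilon$. Put
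\[
\Theta(r)=\epsilon r^{\gamma'}+r^{\gamma'}\int_r^1\varpi(s)s^{-1-\gamma'}ds.
\]
Then for all $x_1\in\ol\Omega\cap B_{1/8}$ and $0<r\le1/8$, the function $u$ is within $Cr^2\Theta(r)$ of a quadratic polynomial on $\ol\Omega\cap B_r(x_1)$.
\end{proposition}

\begin{proof}
In Steps 1--3, let $x_1\in B_{1/2}$, and assume $x_1\in\partial\Omega$ if $\cC=\R^n_+$.

\step{Step 1: Normalization.}
Translate both variables by $x_1$ and dilate by a fixed factor. Then make affine changes within $C\epsilon$ of the identity, and multiply the functions and densities by constants $1+O(\epsilon)$. We can arrange that, at $0$ and $y_1=T(0)$,
\[
D^2_{xy}b=I,\qquad \rho=\bar\rho=1,\qquad\text{both tangent planes are }\partial\cC\ \text{ (if }\cC=\R^n_+).
\]
Indeed, the first condition determines the linear change of $y$ from that of $x$ and the constant multiplying $b$. The two tangent planes then prescribe the images of $e_n^\perp$ and of the line $\R e_n$ under the change of $x$. The ratio of the densities fixes the constant.

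The quadratic Taylor polynomial of $b-x\cdot y$ at $(0,y_1)$ now has no mixed terms, so we may subtract it in a change of frame. The new frame is $(C\epsilon,C\epsilon)$-close to $\cC$, and $b-x\cdot y$ vanishes to second order at $(0,y_1)$.

\step{Step 2: One improvement.}
Consider any $(\epsilon,\delta)$-close frame. After even reflection, $\phi$ from Lemma~\ref{harm} is harmonic in $B_{1/4}$. Let $a+\xi\cdot x+\frac12x\cdot Bx$ be its Taylor polynomial at $0$. Its coefficients are $O(\epsilon)$ and $\operatorname{tr}B=0$. If $\cC=\R^n_+$, then $\xi_n=0$ and $e^{\pm B/2}$ preserve $\cC$. Pass to the frame
\begin{gather*}
x=\theta e^{-B/2}x',\qquad y=\xi+\theta e^{B/2}y',\\
(u',v',b')=\theta^{-2}(u-a-\xi\cdot x,\ v+a,\ b-\xi\cdot x).
\end{gather*}
By Lemma~\ref{harm}, the new $w,w^*$ are bounded in $B_1$ by $C\theta\epsilon+C\theta^{-2}\delta'$. Fix $\theta$ small and then take $\epsilon$ small. The bound becomes $\theta^{\gamma'}\epsilon+C\delta$, and (d) follows from \eqref{disp}.

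\step{Step 3: Repetition.}
Starting from Step 1, we obtain frames $x=\theta^kL_kx'$, $y=\xi_k+\theta^kL_k^{-T}y'$ with $\det L_k=1$. They preserve $\cC$, and in them $b'-x'\cdot y'=\theta^{-2k}(b-x\cdot y)$. By (d), $y_1$ lies in the unit ball of each frame. As long as $\|L_k^{\pm1}\|\le2$, Step 1 therefore gives (a) and (b) for $k\ge1$ with $\delta_k=C\varpi(\theta^k)$. So the frames are $(\epsilon_k,\delta_k)$-close, where
\[
\epsilon_{k+1}=\theta^{\gamma'}\epsilon_k+C\delta_k,\qquad \epsilon_0=\delta_0=C\epsilon.
\]
This gives $\epsilon_k\le C\Theta(\theta^k)$ and $\sum\epsilon_k\le C\bar\epsilon$. The last bound keeps $\|L_k^{\pm1}\|\le2$, so the induction continues. Property (c) in frame $k$ is the required approximation for $r\approx\theta^k$.

\step{Step 4: Interior points near the boundary.}
Let $\cC=\R^n_+$ and $x_1\in\Omega\cap B_{1/8}$. Put $d=\operatorname{dist}(x_1,\partial\Omega)$, and let $z$ be a nearest boundary point. For $r\ge c_0d$, use the polynomials at $z$. For smaller $r$, choose a frame at $z$ with $\theta^k\approx d$ in which $x_1\in B_{1/2}\cap\{x_n\ge c_0\}$; if $d\approx1$, use the original frame. Translate both variables by $x_1$ and dilate by a fixed factor. This gives a frame that is $(C\Theta(d),C\Theta(d))$-close to $\R^n$, with modulus $C\varpi(d\,\cdot)$. Steps 1--3 apply to it and bound the error, divided by $r^2$, by a multiple of
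\[
\Theta(d)(r/d)^{\gamma'}+r^{\gamma'}\int_r^d\varpi(s)s^{-1-\gamma'}ds=\Theta(r).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By Proposition~\ref{blow}, every pair in $\Sigma$ has a frame to which Proposition~\ref{eps} applies. The function $\Theta$ satisfies the Dini condition. Comparing the polynomials at consecutive scales and at nearby points, as in Campanato's theorem, shows that in this frame $u\in C^2(\ol\Omega\cap B_{1/16})$, and that $D^2u$ has modulus $C\int_0^r\Theta\,ds/s$. In case (ii) we choose $\gamma'>\gamma$, and this modulus is $Cr^\gamma$. A finite cover proves the assertions for $u$, and duality proves them for $v$. The identity $Du=D_xb(x,T)$ and its dual show that $T$ and $T^{-1}$ are $C^1$.

For the uniform bound, take any sequence of densities with the given bounds and modulus. Along a subsequence, the densities and the potentials converge uniformly to those of a problem of the same kind. The sets $\Sigma$ accumulate in the limiting graph, so the maps and their inverses converge uniformly. Cover the limiting graph by finitely many frames that satisfy the hypotheses of Proposition~\ref{eps} with room to spare. These frames then serve for all late terms of the subsequence. Hence no sequence can have norms tending to infinity. \qed

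\section{Failure of regularity below the threshold}

We prove Theorem~\ref{counter}. Write $x=(x_1,x'',x_n)$ with $x''\in\R^{n-2}$. Let $J$ exchange $x_1$ and $x_n$, and put
\begin{gather*}
A_\ell=\operatorname{diag}(e^{-\ell},1,\dots,1,e^\ell),\qquad H=x_1^2-x_n^2,\qquad \ax=(e_1+e_n)/\sqrt2,\\
\cC_m=\{x_1,x_n>0,\ |x''|<e^m\sqrt{x_1x_n}\}.
\end{gather*}
The convex cone $\cC_m$ is invariant under $J$ and $A_\ell$. The harmonic polynomial $H$ has zero normal derivative on $\partial\cC_m$, because $DH$ generates the group $A_\ell$. In this section $C$ and $c_0$ depend only on $n$.

\begin{lemma}\label{gapl}
There is $\varkappa\in(0,1)$ with the following property for small $|m|$. Let $\phi$ be a Neumann harmonic function in $\cC_m\cap B_{1/4}$ with $\phi\circ J=-\phi$ and $|\phi|\le1$. Then $\phi=\beta H+O(|x|^{2+\varkappa})$ with $|\beta|\le C$, and $\phi-\beta H$ is orthogonal to $H$ on each $\cC_m\cap\partial B_r$.
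\end{lemma}

\begin{proof}
Expand $\phi$ in the odd Neumann eigenfunctions of $\cC_m\cap\partial B_1$. They are the eigenfunctions of a mixed problem on the half $\{x_1>x_n\}$. There $H>0$, so $H$ is the first eigenfunction, and it is simple. The second eigenvalue depends continuously on $m$, so all other terms have degree at least $2+\varkappa$. The local maximum principle turns the resulting $L^2$ decay into a pointwise bound.
\end{proof}

\subsection{The domains}

\step{The rate.}
Put $\psi(t)=-\log\omega(e^{-t})$, so that $\int^\infty(\psi/t)^2dt<\infty$. Choose a nondecreasing $\psi_1\ge1$ on $[1,\infty)$ with $\int_1^\infty(\psi_1/t)^2dt<\infty$ and $\psi_1/(\psi+\log t)\to\infty$. Set
\[
h(t)=\int_1^\infty\frac{\psi_1(s)}{(s+t)^2}\,ds,\qquad L(t)=\int_{t_0}^{t_0+t}h,\qquad \lambda(\pm L(t))=h(t_0+t)\quad(t\ge0).
\]
The function $h$ decreases to $0$, and $h\in L^2(1,\infty)$ by Hilbert's inequality. Also $h(t)\ge\psi_1(t)/(2t)$ and $|h'|\le2h/t$ for $t\ge1$. Thus $L$ is concave, $L(t)=o(t)$, and
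\begin{equation}\label{Lbig}
L(t)/(\psi(t)+\log t)\to\infty.
\end{equation}
Given a small $\epsilon_*>0$, we take $t_0$ so large that
\begin{equation}\label{lam}
0<\lambda\le\epsilon_*,\qquad |\lambda'|\le\epsilon_*\lambda,\qquad \int_0^\infty\lambda=\int_{t_0}^\infty h^2\le\epsilon_*.
\end{equation}

\step{The cone.}
Put $\Gamma(s)=\int_0^s\lambda$ and $s(x)=\frac12\log(x_n/x_1)$. Define
\[
K_\ell=\{x_1,x_n>0,\ |x''|<e^{\Gamma(\ell+s(x))}\sqrt{x_1x_n}\}=A_\ell^{-1}K_0.
\]
This cone is convex. Indeed, the derivative of $e^{s+\Gamma(s)}$ with respect to $e^{2s}$ is $\frac12(1+\lambda)e^{\Gamma-s}$, which decreases because $\lambda'+\lambda^2<1$. By \eqref{lam},
\begin{equation}\label{Gam}
|\Gamma(\ell+s)-\Gamma(\ell)-\lambda(\ell)s|\le\epsilon_*\lambda(\ell)s^2e^{\epsilon_*|s|}.
\end{equation}
In $B_2$ we have $\sqrt{x_1x_n}\le2e^{-|s(x)|}$. So $K_\ell$ is within Hausdorff distance $C\lambda(\ell)$ of $\cC_{\Gamma(\ell)}$ there.

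\step{Rounding.}
Let $\Psi(r)=\int_0^r\omega\ge\frac12r\omega(r)$, write $x'=(x'',x_n)$, and take $N$ large. The set
\[
E=\{x: N\Psi(|x'|)+x_1^2/\epsilon_*\le x_1\}
\]
is a convex $C^{1,\omega}$ body in $B_{2\epsilon_*}$ with $0\in\partial E$. Let $\Omega_0$ be the interior of $\ol{K_0\cap B_4}+E$. It is convex, and a translate of $E$ touches it from inside at each boundary point. Therefore it is $C^{1,\omega}$. Let $\mathsf p$ be its gauge function about the point $\ax$. For a small $\varsigma'>0$, set
\[
\Omega=\{\mathsf p+\varsigma'|x|^2<1\},\qquad \Lambda=J\Omega.
\]
Then $\Omega\subset\Omega_0\subset\{x_1>0\}$ and $0\in\partial\Omega$, and each $x\in\Omega_0$ is within $C\varsigma'|x|^2$ of $\Omega$. The inner normals of $\Omega$ and $\Lambda$ at $0$ are $e_1$ and $e_n$. The domain $\Omega$ is $C^{1,\omega}$, and $\ol\Omega$ is an intersection of balls of one fixed radius.

For small $\varsigma$, the maps $x\mapsto x+2\varsigma|x|^2y$ are $C^2$-close to the identity on those balls and keep them convex. So A1, A2 and mutual $c$-convexity hold. The MTW expression equals $(4\varsigma+O(\varsigma^2))|\xi|^2|\eta|^2$. Hence L holds, A3s holds for $\varsigma>0$, and Proposition~\ref{homeo} applies. The parameters will be chosen in the order $\epsilon_*,N,\varsigma',\varsigma_0$, with $\varsigma',\varsigma_0\le\epsilon_*$.

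\subsection{Proof of Theorem~\ref{counter}}

Since $b(x,y)=b(Jy,Jx)$, uniqueness of the potentials allows us to normalize them by $v=u\circ J$. For a small $\theta=\theta(n)$ and numbers $\ell_j$ to be chosen, with $\ell_0=0$, frame $j$ is
\[
x=\theta^jA_{\ell_j}\hat x,\qquad y=\theta^jA_{\ell_j}^{-1}\hat y,
\]
with $b,u,v$ divided by $\theta^{2j}$. Denote the source in this frame by $\Omega_j$, and the function $w$ by $w_j$. The target is $J\Omega_j$, the densities are $1$, and $w_j^*=w_j\circ J$. Put $\lambda_j=\lambda(\ell_j)$, $m_j=\Gamma(\ell_j)$ and $\delta_j=C\lambda_j$. We prove by induction that frame $j$ is $(\epsilon_j,\delta_j)$-close to $\cC_{m_j}$, with
\begin{equation}\label{ind}
\epsilon_j\le2^{-j}\epsilon_0+C\lambda_j,\qquad L(c_0j)-1\le\ell_j\le L(Cj)+1.
\end{equation}
As $\epsilon_*\to0$, both domains tend to $\cC_0\cap B_4$ and $b\to x\cdot y$. Hence $u,v\to\frac12|\cdot|^2$ and $T^{\pm1}\to\mathrm{id}$ uniformly. So $\epsilon_0$ is as small as we wish.

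\step{Step 1: The rounding is invisible.}
Assume the bounds on $\ell_j$ in \eqref{ind}. We claim that, in $B_2$, the set $\Omega_j$ is within $\epsilon_*\lambda_j$ of $K_{\ell_j}$, and that $b-x\cdot y$ has $C^2$ norm at most $\epsilon_*\lambda_j$ in frame $j$.

Put $r=\theta^j$. Consider a point $z_0+z\in\Omega_0$, with $z_0\in\ol{K_0}$ and $z\in E$, that lies in the ball $B_2$ of frame $j$. Then $N\Psi(|z'|)\le z_1\le2re^{-\ell_j}$. If $|z'|\ge r^2/\sqrt N$, concavity gives $\omega(|z'|)\ge\omega(r^2)/\sqrt N$. In all cases,
\[
|z'|/r\le CN^{-1/2}\big(r+e^{-\ell_j}/\omega(r^2)\big).
\]
Since $z_0+z_1e_1\in\ol{K_0}$, a multiple of this quantity bounds the distance to $K_{\ell_j}$ in frame $j$. Conversely, $0\in E$, so $\Omega_0\supset K_0\cap B_4$. The passage from $\Omega_0$ to $\Omega$ moves points by at most $C\varsigma're^{3|\ell_j|}$ in frame $j$. The error in the cost is at most $C\varsigma r^2e^{4|\ell_j|}$.

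Now $\lambda_j\ge c_0/(t_0+j)$, and $|\ell_j|\le L(Cj)+1=o(j)$. By \eqref{Lbig} and concavity, $L(c_0j)/(\psi(2j|\log\theta|)+\log j)\to\infty$. So the three errors, divided by $\lambda_j$, are bounded by multiples of $N^{-1/2}$, $\varsigma'$ and $\varsigma$ that do not depend on $j$. The claim follows for large $N$ and small $\varsigma',\varsigma_0$. By convexity, it implies (a) and (b) of Definition~\ref{close}.

\step{Step 2: The next frame.}
Fix $0\le\zeta\in C_c^\infty(1/10,1/5)$ with $\zeta\not\equiv0$, and put $\zeta_r(x)=r^{-n-4}\zeta(|x|/r)$. Define
\[
N_j=\int_{\cC_{m_j}}H^2\zeta_1,\qquad
\alpha_j=\frac1{N_j}\int_{\Omega_j}w_jH\zeta_1,\qquad
\beta_j=\frac1{N_j}\int_{\Omega_j}w_jH\zeta_\theta,
\]
and set $\ell_{j+1}=\ell_j+\beta_j$. Both $\alpha_j$ and $\beta_j$ are $O(\epsilon_j)$.

Because $w_j^*=w_j\circ J$, we may replace $\phi$ in Lemma~\ref{harm} by its odd part. By Lemma~\ref{gapl}, $\beta_j$ differs from the coefficient of $H$ in $\phi$ by at most $C_\theta\delta_j'$, where $\delta_j'=\epsilon_j^{3/2}+\delta_j$. So $|w_j-\beta_jH|\le C\theta^{2+\varkappa}\epsilon_j+C_\theta\delta'_j$ in $B_{2\theta}$. Moreover,
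\[
w_{j+1}(x)=\theta^{-2}w_j(\theta A_{\beta_j}x)-\beta_jH(x)+O(\beta_j^2).
\]
Fix $\theta$ so that $C\theta^\varkappa\le1/4$. Then (c) holds in frame $j+1$ with $\epsilon_{j+1}=\epsilon_j/2+C\lambda_j$, and (d) follows from \eqref{disp}. Since $\lambda_{j+1}/\lambda_j$ is close to $1$, the first bound in \eqref{ind} propagates.

Multiply the last display by $H\zeta_1$, integrate over $\Omega_{j+1}$, and change variables in the first term. The two main terms are $\pm\beta_jN_j+O(\epsilon_j^2)$ and cancel. Hence
\begin{equation}\label{alpha}
\alpha_{j+1}=O(\epsilon_j^2).
\end{equation}

\step{Step 3: The drift.}
Let $\Upsilon(r)$ vanish for $r\ge1/5$ and satisfy
\[
r^{n+3}\Upsilon'(r)=\int_0^r\big(\theta^{-n-4}\zeta(s/\theta)-\zeta(s)\big)s^{n+3}ds.
\]
The right side is nonnegative, and it vanishes near $0$ and for $r\ge1/5$. So $\Upsilon\le0$, and $\Upsilon<0$ near $0$. The smooth function $\Xi=H\,\Upsilon(|x|)$ is odd under $J$, has zero normal derivative on $\partial\cC_{m_j}$, and satisfies $\Delta\Xi=H(\zeta_\theta-\zeta_1)$.

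The transport relation in frame $j$ gives $\int_{\Omega_j}\Xi\circ T=\int_{J\Omega_j}\Xi=-\int_{\Omega_j}\Xi$. By Step 1, $T-x=Dw_j+O(\epsilon_*\lambda_j)$. Taylor expansion and the gradient estimate in Lemma~\ref{harm} give
\[
\int_{\Omega_j}D\Xi\cdot Dw_j=-2\int_{\Omega_j}\Xi+O(\epsilon_j^2+\epsilon_*\lambda_j).
\]
On the left, replace $\Omega_j$ by $\cC_{m_j}+2\delta_j\ax$ and integrate by parts. By \eqref{disp}, the discarded strip contributes $O(\delta_j\sqrt{\epsilon_j})$. The boundary term is $O(\delta_j\epsilon_j)$. Thus
\begin{equation}\label{drift}
N_j(\beta_j-\alpha_j)=2\int_{\Omega_j}\Xi+O(\epsilon_j^2+\lambda_j\sqrt{\epsilon_j}+\epsilon_*\lambda_j).
\end{equation}

By Step 1, replacing $\Omega_j$ by $K_{\ell_j}$ in the last integral costs $O(\epsilon_*\lambda_j)$. By oddness, $\int_{\cC_{m_j}}\Xi=0$. For fixed $x_1,x_n$, the slices of these two cones are concentric balls, and the slice of $\cC_{m_j}$ has radius $R=e^{m_j}\sqrt{x_1x_n}$. By \eqref{Gam}, in $B_2$ the radii differ by $\lambda_js(x)R+O(\epsilon_*\lambda_j)$. Therefore
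\[
\int_{\Omega_j}\Xi=\lambda_j\int_{x_1,x_n>0}s(x)\,R\int_{|x''|=R}\Xi\,d\mathcal H^{n-3}\,dx_1dx_n+O(\epsilon_*\lambda_j).
\]
Since $s(x)H\le0$ and $\Upsilon\le0$, the coefficient of $\lambda_j$ lies between two positive constants. Combining this with \eqref{ind}, \eqref{alpha} and \eqref{drift}, we find for small $\epsilon_*$ that
\[
\beta_j=c_j'\lambda_j+O(2^{-j}\epsilon_0),\qquad c_0\le c_j'\le C.
\]
The same formula holds for $j=0$, since $\alpha_0=O(\epsilon_0)$.

Put $\tilde\ell_j=\sum_{i<j}c_i'\lambda_i$, so that $|\ell_j-\tilde\ell_j|\le1$. By \eqref{lam}, $\lambda\approx\lambda_j$ on $[\tilde\ell_j,\tilde\ell_{j+1}]$. Hence
\[
L^{-1}(\tilde\ell_{j+1})-L^{-1}(\tilde\ell_j)=\int_{\tilde\ell_j}^{\tilde\ell_{j+1}}\frac{d\ell}{\lambda(\ell)}\approx1.
\]
This gives the bounds on $\ell_{j+1}$ in \eqref{ind}. Step 1 now applies to frame $j+1$, and the induction is complete.

\step{Step 4: Conclusion.}
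By \eqref{ind}, $\ell_j\to\infty$, $\ell_j=o(j)$ and $\epsilon_j\to0$. Apply \eqref{disp} in frame $j$. At the origin it gives $|T(0)|\le\theta^je^{\ell_j}\to0$. So $T(0)=0$, and the normals at this pair are orthogonal. For large $j$ the point $z_j=\frac12\theta^je^{-\ell_j}e_1$ lies in $\Omega$, and \eqref{disp} gives $T(z_j)\cdot e_1\ge\frac14\theta^je^{\ell_j}$. Therefore
\[
\frac{|T(z_j)-T(0)|}{|z_j|}\ge\frac12e^{2\ell_j}\to\infty.
\]
Thus $T$ is not Lipschitz. Since $Du=D_xb(x,T)$ and $D_xb(x,\cdot)$ is uniformly bi-Lipschitz, neither is $Du$. \qed

\end{document}
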